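\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\Ev}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Random surfaces with monotone potentials]{Standard Fluctuations for Random Lipschitz Surfaces and for All Monotone Potentials}
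\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider real-valued random surfaces over $\Z^d$, $d\ge2$, with zero boundary values and a nearest-neighbor potential $U$ that is even and nondecreasing on $[0,\infty)$. Beyond the integrability of $e^{-U}$ nothing more is assumed: $U$ may be flat, nonconvex, discontinuous or infinite. We show that in any box the covariance matrix of the surface lies between two constant multiples of that of the Gaussian free field. In particular, the uniformly random Lipschitz function (the hammock model) is localized in every dimension $d\ge3$, and its variance has order $\log N$ in dimension two. This proves, for all monotone potentials, the behavior conjectured by Brascamp, Lieb and Lebowitz in 1975.

\medskip\noindent
\textbf{keywords}: Random surfaces, Lipschitz functions, Localization, Random conductances, Percolation.
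\end{abstract}

\maketitle

\section{Introduction}

This paper is about random surfaces over $\Z^d$, $d\geq2$, whose potential is not uniformly convex. The question is whether their fluctuations have the same size as those of the Gaussian free field.

We prove that they do whenever the potential is a monotone function of the absolute value of the gradient. The main new case is the uniformly random Lipschitz function. This continues the work of Magazinov and Peled \cite{MaP}, Dario \cite{Dar} and Sellke \cite{Sel}. The method comes from the random conductance model, in the form used by Boukhadra \cite{Bou}.

\subsection{Describing the model}
Let $\B^d$ be the set of nearest-neighbor edges of $\Z^d$. Each edge carries a fixed orientation, and $\nabla_e\phi=\phi_y-\phi_x$ if $e$ goes from $x$ to $y$. For $S\subset\Z^d$, let $\BB_S$ be the set of edges with at least one end in $S$, and let $\partial S$ be the set of sites outside $S$ that have a neighbor in $S$. Throughout, $\Lambda\subset\Z^d$ is finite and nonempty, and elements of $\R^\Lambda$ are extended by zero to $\Lambda^c=\Z^d\setminus\Lambda$.

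A \emph{monotone potential} is a function $U:\R\to\R\cup\{+\infty\}$ such that
\begin{equation}\label{hyp}
U\text{ is even},\qquad U\text{ is nondecreasing on }[0,\infty),\qquad 0<\int_\R e^{-U(t)}\,dt<\infty .
\end{equation}
The associated random surface has law
\begin{equation}\label{model}
\mu_\Lambda(d\phi)=\frac1{Z_\Lambda}\prod_{e\in\BB_\Lambda}e^{-U(\nabla_e\phi)}\prod_{x\in\Lambda}d\phi_x .
\end{equation}
Every even convex $U$ with $0<\int e^{-U}<\infty$ satisfies \eqref{hyp}. One example is the \emph{hammock potential}, equal to $0$ on $[-1,1]$ and to $+\infty$ elsewhere. For it, $\mu_\Lambda$ is the uniform measure on the $1$-Lipschitz functions that vanish outside $\Lambda$.

For $U(t)=t^2/2$ we get the Gaussian free field, whose covariance is the Dirichlet Green function $G_\Lambda$. For $f\in\R^\Lambda$, the function $h=G_\Lambda f$ is characterized by
\begin{equation}\label{green}
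\langle f,w\rangle=\sum_{e}\nabla_eh\,\nabla_ew\qquad\text{for all }w\in\R^\Lambda .
\end{equation}
In particular $\langle f,G_\Lambda f\rangle=\sum_e(\nabla_eh)^2$. In the box $B_N=[-N,N]^d\cap\Z^d$, the variance at the origin has order $\log N$ if $d=2$ and is bounded if $d\ge3$.

Brascamp, Lieb and Lebowitz \cite{BLL} expected this behavior for very general potentials, and they mentioned the hammock as a case that their methods did not reach; see also the survey \cite{Vel}. When $\inf U''>0$, the upper bound follows from the Brascamp--Lieb inequality \cite{BL}. The lower bound in $d=2$ is known in wide generality \cite{ISV}. For the hammock it is due to Milo\v s and Peled \cite{MiP}, on the torus, and the use of reflection positivity in their proof was removed by Cohen-Alloro and Peled \cite{CAP}.

Upper bounds without uniform convexity have been harder to obtain. On the torus, Magazinov and Peled \cite{MaP} treated convex potentials with $U''>0$ almost everywhere. Also on the torus, Dario \cite{Dar} treated convex $C^2$ potentials whose second derivative may vanish on an interval but grows polynomially at infinity. Sellke \cite{Sel} proved localization in $d\geq3$, and on many other graphs, for all even potentials with
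$$
U'(t)\ge\min\{\varepsilon t,(1+\varepsilon)/t\}\qquad\text{for }t>0 .
$$
None of these results covers the hammock. Peled \cite{Pel} proved that it is localized when $d$ is sufficiently large. As far as we know, no upper bound of the right order was available for it in low dimensions.

Our starting point is the link with random conductances. For smooth uniformly convex $U$, the Helffer--Sj\"ostrand representation \cite{HS,NS} identifies the covariance with the Green function of a random walk. Its conductances are $U''(\nabla_e\phi_t)$, where $\phi_t$ follows the Langevin dynamics. For the hammock these conductances are extremely degenerate: they vanish except at the null set of times when $|\nabla_e\phi_t|=1$.

Boukhadra \cite{Bou} dealt with degenerate static conductances in two steps. The walk observed on a cluster of strong edges behaves in the standard way. The holes of this cluster are then controlled by the principal eigenvalue of a Feynman--Kac operator, which is estimated along paths leading from each hole to the cluster. We carry this scheme over to the surface.

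\subsection{Main results}
Our main result compares the covariance with $G_\Lambda$ as a quadratic form.

\begin{theorem}\label{th}
Let $d\ge2$ and let $U$ satisfy \eqref{hyp}. There are $c,C\in(0,\infty)$, depending only on $d$ and $U$, such that for every finite $\Lambda\subset\Z^d$ with connected complement and every $f\in\R^\Lambda$,
\begin{equation}\label{main}
c\,\langle f,G_\Lambda f\rangle\le\Var_{\mu_\Lambda}\langle f,\phi\rangle\le C\,\langle f,G_\Lambda f\rangle .
\end{equation}
\end{theorem}

The upper bound is proved as follows. Once some auxiliary variables are fixed, the surface is uniformly distributed on a polytope. The conductance of an edge is then carried by the two faces on which this edge is fully stretched. The Feynman--Kac operator becomes the Laplacian in the height variables, killed on these faces, and we bound its principal eigenvalue from below. The bound is a constant for enough edges to connect a strong cluster of blocks (Lemma~\ref{strong}). Along suitable paths out of a hole, it is an inverse power of the size of the hole (Lemma~\ref{hole}). A comparison of Dirichlet forms replaces the time change of \cite{Bou}.

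Several other ingredients have antecedents. Dario \cite{Dar} used the motion of the surface to make up for a vanishing second derivative. Percolation of good edges appears in \cite{MaP}, and mixture representations of the potential in \cite{BK,Sel}. The Neumann problem in Lemma~\ref{neumann} is a standard tool in convexity; see \cite{Kla}. Lemma~\ref{slack} is a variant of the main theorem of \cite{CAP}, and we prove it by their method of cluster reflections. The lower bound follows the idea of \cite{Ric,MiP} of deforming the surface rigidly across nearly stretched edges.

Taking for $f$ a point mass gives the conjectured behavior of the heights.

\begin{corollary}\label{cor}
Let $U$ satisfy \eqref{hyp}; for instance, let $U$ be the hammock potential.
\begin{enumerate}
\item[(i)] If $d=2$, then $c\log N\le\int\phi_0^2\,d\mu_{B_N}\le C\log N$ for all $N\ge2$.
\item[(ii)] If $d\ge3$, then $\int\phi_x^2\,d\mu_{B_N}\le C$ for all $N$ and $x$. If moreover $U$ is convex, then $\mu_{B_N}(|\phi_x|>t)\le Ce^{-ct}$ for all $t\ge0$.
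\end{enumerate}
\end{corollary}

\begin{remark}
The connectedness of $\Lambda^c$ is used once, in the proof of \eqref{shell}. The lower bound in \eqref{main} holds for every finite $\Lambda$. We do not treat non-monotone potentials or nonzero tilts, and we do not prove that the surface has a Gaussian scaling limit.
\end{remark}

\section{A strong cluster}

We first write $\mu_\Lambda$ as a mixture of uniform measures on polytopes. We then show that the constraints defining these polytopes are seldom nearly saturated, and we use this to define the strong cluster. The letter $C$ stands for constants that depend only on $d$ and $U$.

Adding a constant to $U$, we assume that $U(0+)=0$. Then there is a probability measure $\nu$ on $(0,\infty)$ with $e^{-U(t)}=\nu([|t|,\infty))$ for all but countably many $t$. It satisfies $\int t\,\nu(dt)=\int_0^\infty e^{-U}<\infty$. Given positive \emph{widths} $s=(s_e)_{e\in\BB_\Lambda}$, define the symmetric convex polytope
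$$
K_s=\{\phi\in\R^\Lambda:\ |\nabla_e\phi|\le s_e\text{ for all }e\in\BB_\Lambda\}.
$$
We set $s_e=0$ for $e\notin\BB_\Lambda$. Let $\PP$, with expectation $\EE$, be the law of $(s,\phi)$ proportional to
$$
\one_{\{\phi\in K_s\}}\,d\phi\prod_{e\in\BB_\Lambda}\nu(ds_e).
$$
Under $\PP$, the surface $\phi$ has law $\mu_\Lambda$. Given $s$ it is uniform on $K_s$, and we write $P_s$ and $E_s$ for this conditional law and expectation. For the hammock, all widths in $\BB_\Lambda$ equal $1$.

The \emph{slack} of $e\in\BB_\Lambda$ is $\sigma_e=s_e-|\nabla_e\phi|$. The \emph{faces of $e$} are the two sets $K_s\cap\{\nabla_e\phi=\pm s_e\}$.

\begin{lemma}\label{width}
Let $T\subset\Gamma\subset\B^d$ with $|\Gamma|\le18d$, and suppose that the ends of every edge of $\Gamma$ are joined by a path in $T$. Given the widths outside $\Gamma$, the law of $(s_e)_{e\in\Gamma\cap\BB_\Lambda}$ has density at most $C\prod_{e\in T}(1+s_e)$ with respect to the product of copies of $\nu$.
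\end{lemma}

\begin{proof}
The density is proportional to $\vol K_s$. For positive $r=(r_e)_{e\in T\cap\BB_\Lambda}$, let $V(r)$ be the volume of the set of $\phi$ that obey the constraints outside $\Gamma$ and satisfy $|\nabla_e\phi|\le r_e$ for $e\in T\cap\BB_\Lambda$. As a function of one $r_e$, this volume has the form $\int_{-r_e}^{r_e}p$, where $p(t)$ is proportional to the volume of the section $\{\nabla_e\phi=t\}$ of a symmetric convex set. The function $p$ is even and log-concave, hence nonincreasing in $|t|$. So $V$ is nondecreasing in $r_e$, and $V/r_e$ is nonincreasing in $r_e$.

Choose $r_0>0$ with $\nu([18dr_0,\infty))\ge1/2$, and put $V_0=V(r_0,\dots,r_0)$. Changing one coordinate at a time, we get
$$
\vol K_s\le V\bigl((s_e)_{e\in T\cap\BB_\Lambda}\bigr)\le V_0\prod_{e\in T}\max\{1,s_e/r_0\}.
$$
By the hypothesis on $T$, we have $\vol K_s\ge V_0$ when all widths in $\Gamma\cap\BB_\Lambda$ are at least $18dr_0$. Hence the normalizing constant is at least $2^{-18d}V_0$.
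\end{proof}

With $\Gamma=T=\{e\}$ and $e\in\BB_\Lambda$, the lemma gives
\begin{equation}\label{onewidth}
\PP\bigl(s_e\notin[a,b]\bigm|(s_{e'})_{e'\ne e}\bigr)\le\beta(a,b):=C\int_{[a,b]^c}(1+t)\,\nu(dt),
\end{equation}
and $\beta(a,b)\to0$ as $a\to0$ and $b\to\infty$.

Heavy tails are handled by a device from first-passage percolation \cite{CD}. The ends of an edge $e$ are joined by $2d$ edge-disjoint paths, one of which is $e$ itself. They can be chosen with at most nine edges each and within $\ell^\infty$-distance $2$ of both ends. Fix such paths. Let $\Gamma_e$ be their union, and let $\hat s_e$ be the least of their total widths. Then $|\nabla_e\phi|\le\hat s_e\le s_e$ on $K_s$.

If $\hat s_e>t$, each of the paths has an edge of width larger than $t/9$. Deleting one edge from all the paths but one leaves a set $T$ as in Lemma~\ref{width}. A union bound over the deleted edges and Markov's inequality give
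\begin{equation}\label{bypass}
\PP\bigl(\hat s_e>t\bigm|(s_{e'})_{e'\notin\Gamma_e}\bigr)\le C\,\nu\bigl((t/9,\infty)\bigr)^{2d-1}\le Ct^{1-2d}.
\end{equation}
In particular $\EE\,\hat s_e^{5/2}\le C$. Since \eqref{onewidth} and \eqref{bypass} are conditional bounds, they multiply over events that concern disjoint sets of edges.

\begin{lemma}\label{slack}
For every $\varepsilon\in(0,1)$ there is $\delta=\delta(\varepsilon,d,U)>0$ such that, for all $\Lambda$ and all $A\subset\BB_\Lambda$,
$$
\PP(\sigma_e\le\delta\text{ for all }e\in A)\le\varepsilon^{|A|}.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: reflections.} Fix $s$, a length $L>0$, and $\theta\in\R\setminus L\Z$. Call the points of $\theta+L\Z$ \emph{walls}, and the open intervals between consecutive walls \emph{cells}. We ignore the null set of surfaces that have a height on a wall. The function $\zeta(t)=\dist(t,\theta+2L\Z)$ is invariant under reflection in any wall. For $J\subset\BB_\Lambda$, let $\NN_J$ be the event that for each edge of $J$ the heights at its two ends lie in one cell. We claim that
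\begin{equation}\label{reflect}
P_s(\Ev)\le5^{|J|}P_s(\Ev\cap\NN_J)
\end{equation}
whenever the event $\Ev$ is determined by $(\zeta(\phi_x))_{x\in\Lambda}$ and all edges of $J$ have width at most $L$. By induction it suffices to show that, for an edge $e$ of width at most $L$,
\begin{equation}\label{four}
P_s\bigl((\Ev\cap\NN_J)\setminus\NN_{\{e\}}\bigr)\le4P_s(\Ev\cap\NN_{J\cup\{e\}}).
\end{equation}

Take $\phi$ in the event on the left. The heights at the ends of $e$ lie in adjacent cells, separated by a wall $m$. Link two sites $x,y$ in each of the following cases:
\begin{itemize}
\item both lie in $\Lambda^c$;
\item they form an edge of $J$;
\item they form an edge of $\BB_\Lambda$ and $|\phi_x-m|+|\phi_y-m|>s_{xy}$.
\end{itemize}
Linked sites have heights on the same side of $m$. So the ends of $e$ lie in different linked components, and at least one of these two components is contained in $\Lambda$. Select such a component by a fixed rule, and reflect the heights on it in $m$.

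The new surface is in $K_s$, because an edge leaving the component is not a link. It is in $\Ev\cap\NN_J$, because $\zeta$ is unchanged and the two ends of an edge of $J$ move together. It is also in $\NN_{\{e\}}$. The links computed with the same $m$ are unchanged. Hence $\phi$ can be recovered from its image once we know which end of $e$ was moved, and which of the two walls of the cell now containing both heights is $m$. The map is thus at most four-to-one. It is piecewise an isometry, and \eqref{four} follows.

\smallskip
\emph{Step 2: fixed widths.} Fix $0<a\le b$. Let $A$ consist of $k\ge1$ edges $e=\{u_e,v_e\}$, where the $v_e$ are distinct, pairwise non-adjacent sites of $\Lambda$. Suppose that all edges at the sites $v_e$ have width in $[a,b]$. We show that
\begin{equation}\label{fixed}
P_s(\sigma_e\le\delta\text{ for all }e\in A)\le\gamma^k,\qquad
\gamma=\frac2q\Bigl(\frac{3\cdot5^{2d}\delta}{a}\Bigr)^q,\quad q=\frac a{32b}.
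\end{equation}
We may assume $\gamma\le1$. Take $L=2b$. For $A'\subset A$, let $\Ev(A',\theta)$ be the event that
\begin{equation}\label{position}
\zeta(\phi_{v_e})\le a/4\quad\text{and}\quad\zeta(\phi_{u_e})-\zeta(\phi_{v_e})\ge s_e-\delta
\end{equation}
for all $e\in A'$. Let $J$ be the set of all edges at the sites $v_e$, $e\in A'$.

On $\Ev(A',\theta)\cap\NN_J$, the heights at $v=v_e$ and at its neighbors lie in one cell. There $\zeta(t)=|t-m|$ for one of the two bounding walls $m$; by symmetry, suppose the cell lies above $m$. Consider the interval
$$
I_v=\bigcap_{y\sim v}[\phi_y-s_{vy},\phi_y+s_{vy}]
$$
of admissible values of $\phi_v$. Its upper end is at least $m+a\ge\phi_v+3a/4$. Its lower end is at least $\phi_{u_e}-s_e\ge\phi_v-\delta$. So $|I_v|\ge3a/4$, and $\phi_v$ is within $\delta$ of an end of $I_v$. Given the other heights, the $\phi_{v_e}$ are independent and uniform on the $I_{v_e}$. Together with \eqref{reflect}, this gives
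$$
P_s(\Ev(A',\theta))\le(3\cdot5^{2d}\delta/a)^{|A'|}.
$$

Now fix $\phi$ with $\sigma_e\le\delta$ on $A$, and choose $\theta$ uniformly in $[0,2L)$. If $\phi_{u_e}\ge\phi_{v_e}$, then \eqref{position} holds as soon as $\phi_{v_e}-\theta\in[0,a/4]+2L\Z$, because $a/4+b\le L$. In the opposite case it holds as soon as $\phi_{v_e}-\theta\in[-a/4,0]+2L\Z$. Either event has probability $2q$. Hence, with probability at least $q$, at least $qk$ edges of $A$ satisfy \eqref{position}. Integrating over $\phi$ and summing over the sets $A'$ with $|A'|\ge qk$, we get
$$
q\,P_s(\sigma_e\le\delta\text{ for all }e\in A)\le2^k(3\cdot5^{2d}\delta/a)^{qk}.
$$
This implies \eqref{fixed}.

\smallskip
\emph{Step 3: random widths.} Let $A\subset\BB_\Lambda$ be nonempty, and mark one end in $\Lambda$ of each of its edges. Keep one edge for each marked site, and then keep only the more frequent parity of the marked sites. This leaves $k\ge|A|/(4d)$ edges whose marks are distinct and non-adjacent.

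Suppose $2d\beta(a,b)\le1$. By \eqref{onewidth}, the probability that at least $k/2$ of these marks touch an edge of width outside $[a,b]$ is at most $2^k(2d\beta(a,b))^{k/2}$. For all other $s$, the bound \eqref{fixed} applies to at least $k/2$ edges. Choose $a$ and $b$, and then $\delta$, so that both $8d\beta(a,b)$ and $\gamma$ are at most $\varepsilon^{8d}/4$. The total probability is then at most $2(\varepsilon^{4d}/2)^k\le\varepsilon^{|A|}$.
\end{proof}

We now pass to blocks, reusing the letters $a$ and $b$. Let $\delta$ be given by Lemma~\ref{slack} for $\varepsilon=(8d)^{-2}$. Take an integer $R\ge2$, put $b=\delta R/10$, and take $0<a\le b\le M$. For $i\in\Z^d$, let $Q_i=Ri+\{0,\dots,R-1\}^d$. Let $Q_i'$ and $Q_i''$ be the sets of sites within $\ell^\infty$-distance $R$ and $2R$ of $Q_i$. We call $i$ \emph{good} if the following three conditions hold, and \emph{bad} otherwise.
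\begin{enumerate}
\item[(G1)] Every edge of $\BB_\Lambda\cap\BB_{Q_i''}$ has width in $[a,M]$.
\item[(G2)] Every edge $e\in\BB_{Q_i}$ has $\hat s_e\le b$.
\item[(G3)] Every self-avoiding path that starts in $Q_i'$ and consists of $R$ edges of $\BB_\Lambda$ has total slack at least $5b$.
\end{enumerate}
All but finitely many $i$ are good. The infinite component of the union of the good blocks is our strong cluster.

\begin{lemma}\label{peierls}
For every $\eta>0$, one can choose $R,a,M$, depending only on $\eta,d,U$, so that for every finite $\HH\subset\Z^d$,
$$
\PP(\text{all }i\in\HH\text{ are bad})\le\eta^{|\HH|}.
$$
\end{lemma}

\begin{proof}
Select $k\ge7^{-d}|\HH|$ elements of $\HH$ that are congruent modulo $7$. Their conditions concern disjoint sets of edges. If all of them are bad, then at least $k/3$ violate the same condition.

The probability that $m$ given selected blocks all violate (G1), (G2) or (G3) is at most $\beta_1^m$, $\beta_2^m$ or $\beta_3^m$ respectively, where
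$$
\beta_1=CR^d\beta(a,M),\qquad\beta_2=CR^db^{1-2d},\qquad\beta_3=(3R)^d(2d)^R2^R(8d)^{-R}.
$$
The first two bounds are union bounds based on \eqref{onewidth} and \eqref{bypass}. For the third, note that a path violating (G3) has total slack less than $\delta R/2$, so at least half of its edges have slack at most $\delta$. We sum over the paths and over these subsets of edges, and apply Lemma~\ref{slack}.

As $R\to\infty$, both $\beta_2$ and $\beta_3$ tend to zero. For fixed $R$, the choice of $a$ and $M$ makes $\beta_1$ as small as we wish. The probability in question is at most $3\cdot2^k(\max_j\beta_j)^{k/3}$, and the lemma follows.
\end{proof}

Call two points of $\Z^d$ \emph{$*$-adjacent} if they are at $\ell^\infty$-distance one. Let $\kappa=\kappa(d)\ge1$ be such that at most $\kappa^n$ $*$-connected sets of size $n$ contain a given point. From now on $R,a,M$ are fixed by Lemma~\ref{peierls} with $\eta=(4\kappa^2)^{-5}$.

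\section{Proof of Theorem \ref{th} and Corollary \ref{cor}}

After some preliminaries, we prove the upper bound in Section~\ref{upper}, the lower bound in Section~\ref{lower}, and the corollary in Section~\ref{corproof}. Fix $f\in\R^\Lambda$, and put
$$
g(\phi)=\langle f,\phi\rangle,\qquad h=G_\Lambda f .
$$
Since $K_s$ is symmetric, $E_sg=0$. So we have to estimate $\EE g^2$.

\subsection{Preliminaries}
We write $D$ and $\dv$ for the gradient and the divergence in the height variables. The symbol $\nabla_e$ remains the lattice gradient. Matrices carry the Hilbert--Schmidt norm.

We use the Payne--Weinberger inequality \cite{PW,Beb}: if $K$ is a bounded convex domain in any dimension, $E_K$ is the average over $K$, and $\Phi\in H^1(K)$, then
\begin{equation}\label{pw}
E_K(\Phi-E_K\Phi)^2\le(\diam K)^2\,E_K|D\Phi|^2 .
\end{equation}

The next lemma is the form of the Helffer--Sj\"ostrand representation that we need.

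\begin{lemma}\label{neumann}
For every $s$ there is a vector field $F=(F_x)_{x\in\Lambda}\in H^1(K_s;\R^\Lambda)$ such that
\begin{equation}\label{hs}
E_sg^2=\langle f,E_sF\rangle,\qquad\sum_{x\in\Lambda}E_s|DF_x|^2\le E_sg^2 .
\end{equation}
Moreover, with $F_x=0$ for $x\notin\Lambda$, the function $\nabla_eF$ has zero trace on the faces of $e$, for each $e\in\BB_\Lambda$.
\end{lemma}

\begin{proof}
Let $K^j$ be smooth symmetric convex domains increasing to the interior of $K_s$. The function $g$ has mean zero on $K^j$. So there is a smooth $u_j$ with $-\dv Du_j=g$ in $K^j$ and zero normal derivative on the boundary. For any smooth function with zero normal derivative on a smooth convex domain, the squared Hessian has integral at most that of the squared Laplacian \cite[Theorem 3.1.1.1]{Gri}. Thus
$$
\int_{K^j}|D^2u_j|^2\le\int_{K^j}g^2 .
$$
By \eqref{pw}, the integrals $\int_{K^j}|Du_j|^2=\int_{K^j}gu_j$ are bounded as well.

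Along a subsequence, $\one_{K^j}Du_j$ and $\one_{K^j}D^2u_j$ converge weakly in $L^2(K_s)$. The limits are a field $F\in H^1$ and its derivative, and the inequality in \eqref{hs} follows. For every smooth $\Phi$ we also obtain
$$
\int_{K_s}\langle F,D\Phi\rangle=\int_{K_s}g\,\Phi .
$$
The choice $\Phi=g$ gives the identity in \eqref{hs}. By the Gauss--Green formula, the normal component of $F$ has zero trace on the boundary of $K_s$. On a face of $e$, this component is a nonzero multiple of $\nabla_eF$.
\end{proof}

Until the proof of \eqref{quenched} is complete, $s$ is fixed and $F$ is this field. For finite $S\subset\Z^d$, put
$$
\DD(S)=\sum_{z\in S\cap\Lambda}E_s|DF_z|^2,\qquad W_S=\sum_{e\in\BB_S}\hat s_e .
$$

For nonempty $S\subset\Lambda$, an \emph{$S$-slice} is the set of $\phi\in K_s$ with prescribed heights outside $S$. It is a convex polytope in $\R^S$, and the conditional law of $\phi$ on it is uniform. An edge $e\in\BB_S$ is \emph{$\alpha$-exposed} in the slice $K$ if there is $w\in\R^S\setminus\{0\}$ with the following property: the points $\phi\in K$ whose half-line $\phi+\R_+w$ leaves $K$ through a face of $e$ fill at least a fraction $\alpha$ of the volume of $K$.

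The proof of the next lemma is a lower bound on the principal eigenvalue of the Laplacian in $K$, killed on the faces of $e$ and reflected on the other faces.

\begin{lemma}\label{eigen}
For almost every $S$-slice $K$ and every edge $e$ that is $\alpha$-exposed in it,
$$
E_K(\nabla_eF)^2\le36\,\alpha^{-1}|S|\,W_S^2\,E_K|D\nabla_eF|^2 .
$$
\end{lemma}

\begin{proof}
Put $\Phi=\nabla_eF$. Approximate $\Phi$ in $H^1(K_s)$ by smooth functions, and apply Fubini's theorem in $K_s$ and on its faces. This shows that, for almost every slice, $\Phi$ belongs to $H^1(K)$ and has zero trace on the faces of $e$.

Every site of $S$ is joined to $\partial S$ by a path in $\BB_S$. Hence $\diam K\le\lambda:=2|S|^{1/2}W_S$.

Let $Z\subset K$ be the set of points in the definition of exposure. It is a union of parallel chords. On almost every one of them, $\Phi$ is absolutely continuous and vanishes at one end. With $\|\cdot\|$ the norm of $L^2(E_K)$, this gives $\|\Phi\one_Z\|\le\lambda\|D\Phi\|$. By \eqref{pw},
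$$
\alpha^{1/2}|E_K\Phi|\le\|\Phi\one_Z\|+\|\Phi-E_K\Phi\|\le2\lambda\|D\Phi\| .
$$
One more application of \eqref{pw} yields $\|\Phi\|\le3\alpha^{-1/2}\lambda\|D\Phi\|$.
\end{proof}

\subsection{Proof of the upper bound}\label{upper}
We first show that in a good block every edge behaves as if it had a conductance of order one.

\begin{lemma}\label{strong}
For every $i\in\Z^d$ and every $e\in\BB_{Q_i}$,
$$
E_s\bigl[\one_{\{i\text{ is good}\}}(\nabla_eF)^2\bigr]\le C\,\DD(Q_i').
$$
\end{lemma}

\begin{proof}
We may assume that $e=\{x,y\}\in\BB_\Lambda$ and that $P_s(i\text{ is good})>0$. Then (G1) and (G2) hold, since they depend only on $s$. Let $S=\Lambda\cap Q_i''$.

Form a graph $\G$ from the edges of $\BB_S$ by gluing all sites of $\Lambda^c$ into a single vertex $o$. Among parallel edges to $o$, keep only one, of minimal width. The constraints of the edges of $\G$ then define the $S$-slices. We call the vertices of $\G$ that lie in $\Lambda\setminus S$ \emph{remote}.

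\smallskip
\emph{Step 1: a path of edges without shortcuts.} Let $\pi$ be a self-avoiding path from $x$ to $y$ in $\G$ that minimizes $\sum_{e'\in\pi}(s_{e'}-a/2)$. This path depends only on $s$. All widths in $\G$ are at least $a$, so $s_{e'}\le2(s_{e'}-a/2)$. Hence the total width of $\pi$ is at most $2\hat s_e\le2b$.

Each vertex of $\pi$ other than $o$ is joined to $x$ or $y$ by a part of $\pi$ that avoids $o$. This part is a lattice path of total slack at most $2b$. By (G3), which holds for some $\phi\in K_s$, it has fewer than $R$ edges. So all vertices of $\pi$ other than $o$ lie in $Q_i'$.

Let $e'=\{u,v\}$ be an edge of $\pi$. Any other self-avoiding path from $u$ to $v$ in $\G$ has at least two edges. By the minimality of $\pi$,
\begin{equation}\label{margin}
\text{every such path has total width at least }s_{e'}+a/2 .
\end{equation}

\smallskip
\emph{Step 2: overstretching $e'$.} Let $K$ be an $S$-slice that contains a surface $\phi^0$ for which $i$ is good. Give each oriented edge $(z,z')$ of $\G$ the length
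$$
\ell(z,z')=s_{zz'}-\phi^0_z+\phi^0_{z'} .
$$
This length is at least the slack of the edge in $\phi^0$. Put $\tau=s_{e'}+a/2-\phi_u^0+\phi^0_v$. Since $s_{e'}\le2b$ and $a\le b$, we have $0<\tau\le5b$.

Let $\G^*$ be obtained from $\G$ by deleting $e'$ and merging $o$ and all remote vertices into one vertex $\star$. Edges keep their lengths. Let $\rho(z)\in[0,\infty]$ be the least length of an oriented path from $u$ to $z$ in $\G^*$.

We claim that $\rho(v)\ge\tau$. Take a self-avoiding path from $u$ to $v$ in $\G^*$. If none of its edges has a remote end, it is a path in $\G$ that avoids $e'$. Its length then equals its total width minus $\phi^0_u-\phi^0_v$, which is at least $\tau$ by \eqref{margin}. Otherwise, its part between $\star$ and one of $u,v$ is a self-avoiding lattice path that joins $Q_i'$ to a site outside $Q_i''$. That part has at least $R$ edges, so by (G3) its length is at least $5b\ge\tau$. This proves the claim.

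Now define
$$
w_z=(\tau-\rho(z))_+-(\tau-\rho(\star))_+ .
$$
Then $w_\star=0$, so $w\in\R^S$. Also $w_u-w_v=\tau$, and $w_z-w_{z'}\le\ell(z,z')$ on every oriented edge of $\G^*$. Therefore $\psi=\phi^0+w$ satisfies the constraints of all edges of $\G$ except $e'$, while
$$
\psi_u-\psi_v=s_{e'}+a/2 .
$$

\smallskip
\emph{Step 3: exposure.} Let $t=a/(10b)$ and $\phi\in K$. The point $(1-t)\phi^0+t\phi$ lies in $K$. Moving it in the direction $w$, we reach $(1-t)\psi+t\phi$. By convexity, all constraints of $\G$ except that of $e'$ hold along the way. At the final point, the difference between the heights at $u$ and $v$ is at least
$$
s_{e'}+a/2-t(2s_{e'}+a/2)>s_{e'} .
$$
So the half-line leaves $K$ through a face of $e'$. The starting points fill a fraction $t^{|S|}$ of $K$, and hence $e'$ is $t^{|S|}$-exposed in $K$.

Here $|S|\le(5R)^d$ and $W_S\le2d|S|M$, so both are bounded by constants. Apply Lemma~\ref{eigen} on the slices that meet the event that $i$ is good. The other slices do not contribute, and we get
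$$
E_s\bigl[\one_{\{i\text{ is good}\}}(\nabla_{e'}F)^2\bigr]\le C\,E_s|D\nabla_{e'}F|^2\le C\,\DD(Q_i').
$$
Finally, $F$ vanishes on $\Lambda^c$, so $|\nabla_eF|\le\sum_{e'\in\pi}|\nabla_{e'}F|$. Since $\pi$ has at most $(3R)^d$ edges, the lemma follows.
\end{proof}

The next lemma will be applied to the holes. It assumes nothing about the surface, and its cost is only polynomial in $|S|$. For nonempty $S\subset\Lambda$, put
$$
Y_S=\max_{x\in S}\min_{z\in\partial S}|F_x-F_z| ,
$$
and put $Y_\emptyset=0$.

\begin{lemma}\label{hole}
For every $S\subset\Lambda$, we have $E_sY_S^2\le C\,|S|^3\,W_S^2\,\DD(S\cup\partial S)$.
\end{lemma}

\begin{proof}
Fix an $S$-slice $K$, and let $\alpha=1/(2d|S|)$. For nonempty $A\subset S$, every half-line with direction $\one_A$ leaves $K$ through a face of an edge that has exactly one end in $A$. There are at most $2d|S|$ such edges, so one of them is $\alpha$-exposed.

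It follows that every $x\in S$ is joined to $\partial S$ by $\alpha$-exposed edges. Otherwise, taking for $A$ the set of sites joined to $x$ by such edges would give a contradiction. The connecting path can be chosen with at most $|S|$ edges. By the Cauchy--Schwarz inequality and Lemma~\ref{eigen},
$$
E_KY_S^2\le|S|\sum_{e\ \alpha\text{-exposed}}E_K(\nabla_eF)^2\le C|S|^3W_S^2\sum_{e\in\BB_S}E_K|D\nabla_eF|^2 .
$$
It remains to average over the slices.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th}]
Let $e=\{x,y\}\in\BB_\Lambda$, with $x\in Q_i$.

\smallskip
\emph{Step 1: from a hole to the strong cluster.} Let $\HH\ni i$ be a finite $*$-connected set. Let $\mathcal O$ be the infinite nearest-neighbor component of $\Z^d\setminus\HH$, and let $\partial^*\HH$ be the set of points of $\mathcal O$ that are $*$-adjacent to $\HH$. For any finite $*$-connected $\HH$, the set $\partial^*\HH$ is nearest-neighbor connected \cite[Lemma 2.23]{Kes}; see also \cite{Tim}. Put
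$$
H=\bigcup_{j\notin\mathcal O}Q_j,\qquad\Sigma=\bigcup_{j\in\partial^*\HH}Q_j,\qquad S=H\cap\Lambda .
$$
Then $H$ is finite, $\Sigma$ is connected, and $\partial H\subset\Sigma$.

If $H$ contains a site of $\Lambda^c$, then so does $\partial H$, because $\Lambda^c$ is connected and infinite. Since $F$ vanishes on $\Lambda^c$, it follows that every value taken by $F$ on $\partial S\cup(H\setminus\Lambda)$ is also taken on $\Sigma$. As $x,y\in H\cup\Sigma$, we obtain
\begin{equation}\label{shell}
|\nabla_eF|\le2Y_S+\max_{z,z'\in\Sigma}|F_z-F_{z'}| .
\end{equation}

Suppose that $i$ is bad and that $\HH$ is its $*$-connected component of bad points. Then all points of $\partial^*\HH$ are good, and \eqref{shell} gives $|\nabla_eF|\le Z_\HH$, where
$$
Z_\HH=2Y_S+\sum_{j\in\partial^*\HH}\one_{\{j\text{ is good}\}}\sum_{e'\in\BB_{Q_j}}|\nabla_{e'}F| .
$$

For $n\ge0$, let $\Delta_n=\Delta_n(e)$ be the box $x+B_{(n+2)R}$. If $|\HH|=n$, this box contains $S\cup\partial S$ and all the sets $Q_j'$ with $j\in\partial^*\HH$. Lemmas~\ref{strong} and~\ref{hole} therefore give, for each fixed $\HH$ of size $n$,
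\begin{equation}\label{Z}
E_sZ_\HH^2\le Cn^{3d}(1+W_{\Delta_n})^2\,\DD(\Delta_n).
\end{equation}

\smallskip
\emph{Step 2: summing over the holes.} Put $p_0(s)=1$. For $n\ge1$, put
$$
p_n(s)=\sum_{\HH}P_s(\text{all }j\in\HH\text{ are bad}),
$$
where the sum runs over the at most $\kappa^n$ $*$-connected sets of size $n$ that contain $i$. On the event that $i$ is good, we use Lemma~\ref{strong}. On its complement, we sum over the possible components $\HH$ and use \eqref{Z}. By the Cauchy--Schwarz inequality,
$$
E_s|\nabla_eF|\le C\sum_{n\ge0}\bigl(\kappa^np_n(s)(n+1)^{3d}\bigr)^{1/2}(1+W_{\Delta_n})\,\DD(\Delta_n)^{1/2}.
$$
A second application of this inequality gives
\begin{equation}\label{edge}
(E_s|\nabla_eF|)^2\le C\,r_e(s)\sum_{n\ge0}2^{-n}\DD(\Delta_n(e)),
\end{equation}
where
$$
r_e(s)=\sum_{n\ge0}(2\kappa)^n(n+1)^{3d}\,p_n(s)\,(1+W_{\Delta_n})^2 .
$$

These random resistances have bounded mean. Indeed, \eqref{bypass} shows that $1+W_{\Delta_n}$ has $L^{5/2}(\PP)$-norm at most $C(n+1)^d$. By H\"older's inequality with exponents $5$ and $5/4$, and by Lemma~\ref{peierls},
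\begin{equation}\label{mean}
\EE\,r_e\le C\sum_{n\ge0}(2\kappa^2)^n(n+1)^{5d}\eta^{n/5}=C\sum_{n\ge0}2^{-n}(n+1)^{5d}<\infty .
\end{equation}
In particular, for almost every $s$ all the $r_e(s)$ are finite.

\smallskip
\emph{Step 3: comparison of Dirichlet forms.} A given site belongs to $\Delta_n(e)$ for at most $C(n+1)^d$ edges $e$. So \eqref{edge} and the inequality in \eqref{hs} yield
$$
\sum_{e\in\BB_\Lambda}\frac{(\nabla_eE_sF)^2}{r_e(s)}\le C\,\DD(\Lambda)\le C\,E_sg^2 .
$$
By the identity in \eqref{hs} and by \eqref{green},
$$
E_sg^2=\sum_{e\in\BB_\Lambda}\nabla_eh\,\nabla_eE_sF\le C\Bigl(\sum_{e\in\BB_\Lambda}r_e(s)(\nabla_eh)^2\Bigr)^{1/2}(E_sg^2)^{1/2}.
$$
Since $K_s$ is bounded, $E_sg^2$ is finite, and hence
\begin{equation}\label{quenched}
E_sg^2\le C\sum_{e\in\BB_\Lambda}r_e(s)(\nabla_eh)^2 .
\end{equation}
The field $F$ no longer appears. Averaging \eqref{quenched} over $s$ and using \eqref{mean}, we get
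$$
\EE g^2\le C\sum_e(\nabla_eh)^2=C\langle f,G_\Lambda f\rangle .\qedhere
$$
\end{proof}

\subsection{Proof of the lower bound}\label{lower}
Let $X$ be a smooth vector field on $K_s$ such that $\nabla_eX=0$ on the faces of $e$, for every $e\in\BB_\Lambda$. This means that $X$ is tangent to the boundary. The field $X\dv X-(X\cdot D)X$ is then tangent as well, because the faces are flat. Its divergence is $(\dv X)^2-\tr((DX)^2)$. The divergence theorem therefore gives
\begin{equation}\label{ibp}
E_s\langle f,X\rangle=-E_s[g\dv X],\qquad E_s(\dv X)^2=E_s\tr((DX)^2)\le E_s|DX|^2 .
\end{equation}
We construct such a field that is close to the constant field $h$.

Let $\delta_1>0$. Call an edge of $\BB_\Lambda$ \emph{tight} if its slack is at most $\delta_1$. Let $\TT_e$ be the set of edges in the connected component of tight edges that contains $e$, with $\TT_e=\emptyset$ if $e$ is not tight. At most $C^n$ connected sets of $n$ edges contain $e$. So by Lemma~\ref{slack} we can fix $\delta_1=\delta_1(d,U)$ such that
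\begin{equation}\label{tight}
\EE|\TT_e|^4\le\frac1{32d}\qquad\text{for all }e .
\end{equation}

Choose a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$, $\chi=0$ on $[\delta_1,\infty)$, and $|\chi'|\le2/\delta_1$. Put
$$
\chi_e(\phi)=1-\bigl(1-\chi(s_e-\nabla_e\phi)\bigr)\bigl(1-\chi(s_e+\nabla_e\phi)\bigr).
$$
Then $\chi_e=1$ on the faces of $e$, and $|D\chi_e|\le6/\delta_1$. Both $\chi_e$ and $D\chi_e$ vanish when $e$ is not tight.

For $\xi\subset\BB_\Lambda$, let $h^\xi_x=0$ if the $\xi$-component of $x$ meets $\Lambda^c$. Otherwise let $h^\xi_x$ be the average of $h$ over this component. Define
$$
X(\phi)=\sum_{\xi\subset\BB_\Lambda}h^\xi\prod_{e\in\xi}\chi_e(\phi)\prod_{e\in\BB_\Lambda\setminus\xi}(1-\chi_e(\phi)).
$$
This field is smooth. It is tangent to the boundary, because $\nabla_eh^\xi=0$ for $e\in\xi$.

Let $\TT(x)$ be the set of edges in the tight component of the site $x$, and put $m_x=\sum_{e\in\TT(x)}|\nabla_eh|$. At a given $\phi$, only sets $\xi$ of tight edges contribute to $X$ and $DX$. For such sets, $h^\xi_x$ depends only on $\xi\cap\TT(x)$ and lies between the extreme values of $h$ on the tight component of $x$. Therefore
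$$
|X_x-h_x|\le m_x,\qquad|DX_x|\le6\delta_1^{-1}|\TT(x)|\,m_x .
$$
A component with $n\ge1$ edges has at most $2n$ sites. Summing the squares of these bounds over $x$ gives
$$
|X-h|^2\le2\sum_e|\TT_e|^2(\nabla_eh)^2,\qquad|DX|^2\le72\,\delta_1^{-2}\sum_e|\TT_e|^4(\nabla_eh)^2 .
$$

Write $I=\sum_e(\nabla_eh)^2=\langle f,h\rangle$. By \eqref{tight}, we have $\EE|X-h|^2\le I/(16d)$ and $\EE|DX|^2\le CI$. Since $f_x=\sum_{y\sim x}(h_x-h_y)$ on $\Lambda$, we also have $|f|^2\le4dI$. Hence
$$
\EE\langle f,X\rangle\ge I-|f|\,\bigl(\EE|X-h|^2\bigr)^{1/2}\ge I/2 .
$$
On the other hand, \eqref{ibp} gives $\EE\langle f,X\rangle\le(\EE g^2)^{1/2}(CI)^{1/2}$. Thus $\EE g^2\ge cI$, and the proof of Theorem~\ref{th} is complete.\qed

\subsection{Proof of Corollary \ref{cor}}\label{corproof}
The complement of $B_N$ is connected, since $d\ge2$. Apply Theorem~\ref{th} with $f=\one_{\{x\}}$, and recall that $\phi_x$ is symmetric. If $d=2$, then $G_{B_N}(0,0)$ has order $\log N$. If $d\ge3$, then $G_{B_N}(x,x)$ is bounded by the Green function of $\Z^d$ at the origin, which is finite. This proves the variance bounds.

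If $U$ is convex, then $\mu_{B_N}$ is log-concave, and so is the law of $\phi_x$ by Pr\'ekopa's theorem. A log-concave real random variable with second moment at most one exceeds $t>1$ in absolute value with probability at most $e^{1-t}$ \cite[Lemma 5.7]{LV}. After rescaling, this gives the tail bound.\qed

\end{document}
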